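\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Exponent theorems at every chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cohen, Moore, and Neisendorfer showed that the double suspension has an
inverse up to multiplication by $p$. We prove a theorem of this kind at every
prime and every height $h\geq 1$. With coefficients in a finite complex of
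type $h$, any $v_h$-periodic equivalence between spherically resolved spaces
has an inverse up to a power of $v_h$, and a spherically resolved space with
no $v_h$-periodic homotopy has a $v_h$-exponent. We obtain uniform exponents
for the fibers of all the higher suspensions, and a bound for the stable
$v_1$-torsion which can originate on a given sphere.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The double suspension $E^2\colon S^{2n-1}\to\Omega^2S^{2n+1}$ is a rational
equivalence, so after localizing at a prime $p$ each homotopy class of its
fiber $W_n$ is killed by a power of $p$. James~\cite{J} and Toda~\cite{To}
discovered that a single power kills them all. For odd $p$, Cohen, Moore, and
Neisendorfer~\cite{CMN,N} found the best form of this result: there is a map
\[\pi\colon\Omega^2S^{2n+1}\longrightarrow S^{2n-1}\]
whose composites with $E^2$ are multiplication by $p$. The fiber of $\pi$
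deloops to Anick's space $T$ \cite{A,GT}.

Gray~\cite{G} regarded these facts as the first stage of a hierarchy of $EHP$
sequences, in whose later stages the role of $p$ passes to $v_1,v_2,\dots$.
The secondary $EHP$ fibrations of Gray and Theriault~\cite{GT} belong to this
program. The higher analogues of the rational equivalence $E^2$ have been
known for a long time, by work of Mahowald and Thompson~\cite{M,Th,MT} at
height one and of Arone and Mahowald~\cite{AM,Ar} in general. The higher
analogues of the exponent theorem have been missing. The problem of
$v_1$-exponents is on Hovey's list~\cite{Ho}, and that of $v_h$-exponents is
raised by Heuts~\cite{He}. The closest result we know of is Wang's
calculation~\cite{Wa} that, for $p\geq 5$, the class $v_1^2$ acts trivially
on the $K(2)$-local unstable homotopy groups of $S^3$. Here we prove exponent
theorems at all primes and heights. They concern actual homotopy groups, with
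no chromatic localization, and they hold on the level of spaces.

Fix a prime $p$ and a height $h\geq 1$. Let $K$ be a finite suspension of
type~$h$ whose reduced integral homology is $p$-torsion, and let
$v\colon\Sigma^dK\to K$ be a $v_h$-self map with $d>0$ \cite{HS}. For a
pointed space $X$, write $X^K$ for the pointed mapping space and
$\pi_*(X;K)$ for $\pi_*(X^K)$. Iterating $v$ gives maps
\[v^e\colon X^K\longrightarrow\Omega^{ed}X^K.\]
Let $\Phi$ be the Bousfield--Kuhn functor of height $h$, so that
$\pi_*((\Phi X)^K)=v^{-1}\pi_*(X;K)$.

The \emph{spherically resolved} spaces form the smallest class which contains
the spheres and their $p$-localizations, is closed under homotopy retracts,
and contains the third term of a homotopy fibration whenever it contains the
other two. Examples are $W_n$, $BW_n$, $S^{2n+1}\{p^r\}$, Anick's spaces, the
Stiefel manifolds, and the classical groups.

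\begin{theorem}
\label{main}
Let $X$ be spherically resolved. Then:
\begin{enumerate}
\item[(a)] if $v^{-1}\pi_*(X;K)=0$, then $v^e\colon X^K\to\Omega^{ed}X^K$ is
  null homotopic for some~$e$, and so $v^e\cdot\pi_*(X;K)=0$;
\item[(b)] if $Y$ is spherically resolved and $f\colon X\to Y$ induces an
  isomorphism on $v^{-1}\pi_*(-;K)$, then for some $e$ there is a map
  \[\pi\colon Y^K\longrightarrow\Omega^{ed}X^K\]
  with $\pi\circ f^K\simeq v^e$ and $\Omega^{ed}f^K\circ\pi\simeq v^e$;
\item[(c)] for an arbitrary pointed space $Y$, the functor $\Phi$ induces an
  isomorphism
  \[\colim_{a,e}\,[\Omega^aX,\Omega^{a+ed}Y^K]\cong[\Phi X,(\Phi Y)^K].\]
\end{enumerate}
\end{theorem}

Part~(a) corresponds to the theorem of James and Toda, and part~(b) to the
map of Cohen, Moore, and Neisendorfer. Both follow from part~(c).

The exponent of $W_n$ has a bound independent of $n$, and this feature also
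persists. Using the calculus of Weiss, Arone~\cite{Ar} defined functors $F_k$
with $F_1(X)=X$ and natural homotopy fibrations
\begin{equation}
\label{eqA}
\tag{A}
F_{k+1}(X)\longrightarrow F_k(X)\stackrel{\sigma_k}{\longrightarrow}
\Omega^{2k}F_k(\Sigma^2X).
\end{equation}
Here $\sigma_1=E^2$ and $F_2(S^{2n-1})=W_n$, and for $p=2$ the map
$\sigma_2\colon W_n\to\Omega^4W_{n+1}$ is a secondary suspension. On odd
spheres, $\sigma_k$ is a $v_h$-periodic equivalence when $k\geq p^h$.

\begin{theorem}
\label{uniform}
Let $k\geq p^h$. There is an $e$, independent of $n$, such that $v^e$ is null
homotopic on $F_{k+1}(S^{2n+1})^K$ for all $n\geq 1$. Consequently, on these
spheres, $v^{te}$ annihilates the kernel and cokernel of the $t$-fold iterate
of $\sigma_k$ on $\pi_i(-;K)$ for all $i\geq 1$.
\end{theorem}

At height one there are two consequences for the spheres themselves. The
first says that, modulo $v_1$-torsion of bounded order, all odd spheres above
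the circle have the same mod-$p$ homotopy groups.

\begin{theorem}
\label{heightone}
Suppose $h=1$ and $n\geq 1$.
\begin{enumerate}
\item[(a)] Let $p$ be odd, $K$ a mod-$p$ Moore space, and $v$ the Adams map.
  For some $e$ there is a map
  \[\theta\colon(S^3)^K\longrightarrow\Omega^{2n-2+ed}(S^{2n+1})^K\]
  such that, on homotopy groups, $v^{2e}$ kills the kernel of $\theta$ and
  every multiple of $v^{2e}$ in degree at least $2n-2+2ed$ is in the image of
  $\theta$. The $v$-power torsion in $\pi_*(S^{2n+1};K)$ has bounded order if
  and only if that in $\pi_*(S^3;K)$ does.
\item[(b)] For any $p$ and $K$ there is an $e$ such that $v^e$ annihilates
  all the $v$-power torsion in the image of
  $E^\infty\colon\pi_*(S^n;K)\to\pi^s_*(S^n;K)$.
\end{enumerate}
\end{theorem}

Our method extends the argument by which Arone and Mahowald~\cite{AM} proved
that the Goodwillie tower of a sphere converges in periodic homotopy. They
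push one homotopy class up the tower using vanishing lines, and the power of
$v$ required grows with the degree of the class. To obtain an exponent we
must treat a map defined on the infinite complex $\Omega^NS^m$. We do this by
requiring all maps and homotopies to be natural in the sphere. Naturality
prevents the $k^{th}$ Snaith summand of $\Omega^NS^m$ from mapping to the
layer of degree $p^j$ unless $k\leq p^j$. The summands which remain have
dimension at most $(m-1)p^j$, while the layer has no cells below dimension
$mp^j-j$. This gap grows fast enough for the vanishing line argument to
terminate. The outcome is a factorization through loops on a finite complex,
Theorem~\ref{factor}, from which the other results are deduced.

We do not determine the least values of $e$. Nor do we decide whether all the
$v_1$-torsion in $\pi_*(S^{2n+1};\Z/p)$ has bounded order, as Hovey's problem
and Wang's calculation suggest. Theorem~\ref{heightone} proves this for the
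stable image, and for odd $p$ it reduces the full question to $S^3$.

\section{The factorization theorem}
\label{sec:factor}

Spaces are pointed, limits and colimits of spaces and spectra are homotopy
limits and colimits, and cohomology has $\Fp$ coefficients. The dual of a
finite complex $C$ is written $C^\vee$. Loop coordinates are reordered
without comment.

Let $\cJ$ be the topological category of finite dimensional complex inner
product spaces and isometric embeddings, and let $\cF$ be the
$\infty$-category of functors from $\cJ$ to pointed spaces. We write $\Nat$
for mapping spaces in $\cF$, and $\nat$ for mapping spectra between spectrum
valued functors. An object $A$ of $\cF$ is \emph{finite} if it can be built
from the functors $\cJ(V,-)_+$ by finite colimits. In that case $\Nat(A,-)$
commutes with sequential colimits and $A(0)$ is a finite complex.

Fix $N\geq 2$. Let $\Conf_k$ be the space of $k$-tuples of distinct points in
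$\R^N$, and let $\xi_k$ be the vector bundle over $\Conf_k/\Sigma_k$
associated to the permutation representation $\R^k$. By a theorem of
F.~Cohen, R.~Cohen, Kuhn, and Neisendorfer~\cite{CCKN}, $\xi_k$ has finite
stable order, and the $p$-primary part of this order is bounded independently
of $k$. Choose a power $q\geq N$ of $p$ which is divisible by all these
$p$-primary parts. Write $uV=\C^u\otimes V$, and define $G_m\in\cF$ by
\[G_m(V)=S^m\wedge S^{qV}.\]

\begin{theorem}
\label{factor}
Let $m>N$ be odd. Let $L$ be a finite suspension whose reduced integral
homology is $p$-torsion, let $w\colon\Sigma^dL\to L$ be a map with $d>0$, and
let $\alpha\colon\Omega^NG_m\to G_m^L$ be a map in $\cF$. Then there are a
finite object $A$ and integers $M$ and~$e$, with $ed\geq M$, such that
$w^e\circ\alpha$ is homotopic in $\cF$ to a composite
\[\Omega^NG_m\stackrel{H}{\longrightarrow}\Omega^MA
  \xrightarrow{\Omega^Mg}\Omega^{ed}G_m^L\]
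for some $g\colon A\to\Omega^{ed-M}G_m^L$.
\end{theorem}

The proof uses two known theorems and three lemmas. We start with the
derivatives of Weiss~\cite{We}, in their unitary form~\cite{Ar,Ta}. Let
$\cJ_u(V,V')$ be the Thom space of the bundle over $\cJ(V,V')$ whose fiber at
$f$ is $\C^u\otimes f(V)^\perp$. Thus $\cJ_0(V,-)=\cJ(V,-)_+$ and
$\cJ_u(0,V)=S^{uV}$. For a functor $F$ from $\cJ$ to spectra, put
\[F^{(u)}(V)=\nat(\Sigma^\infty\cJ_u(V,-),F).\]

\begin{theorem}[Weiss]
\label{weiss}
\leavevmode
\begin{enumerate}
\item[(a)] There are cofibration sequences
  \[S^{2u}\wedge\cJ_u(V\oplus\C,-)\longrightarrow\cJ_u(V,-)
    \longrightarrow\cJ_{u+1}(V,-).\]
  Hence $V\mapsto S^{uV}$ is finite, and there are fibration sequences,
  natural in $F$,
  \[F^{(u+1)}(V)\longrightarrow F^{(u)}(V)\longrightarrow
    \Sigma^{-2u}F^{(u)}(V\oplus\C).\]
\item[(b)] Let $W$ be a unitary representation of a finite group $\Gamma$,
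  let $\Theta$ be a spectrum with a $\Gamma$-action, and let
  $F(V)=(\Theta\wedge S^{W\otimes V})_{h\Gamma}$. Then
  \[F^{(u)}(V)\simeq
    (\cJ(\C^u,W)_+\wedge\Theta\wedge S^{W\otimes V})_{h\Gamma},\]
  and $F^{(u+1)}(V)\to F^{(u)}(V)$ is induced by restriction from $\C^{u+1}$
  to $\C^u$. \qed
\end{enumerate}
\end{theorem}

Part~(a) is \cite[Proposition 1.2]{We}. Part~(b) is \cite[Example 5.7]{We},
applied to the $U(W)$-spectrum induced from $\Theta$.

Next, let $P_kX$ be the $k^{th}$ stage of the Goodwillie tower of the
identity, and let $\Omega^\infty D_kX$ be its $k^{th}$ layer, both localized
at $p$. Let $\cA$ be the Steenrod algebra. The subalgebra $\cA(j-1)$ is
generated by the $Sq^i$ with $i<2^j$ if $p=2$, and by $\beta$ and the
$\mathcal{P}^i$ with $i<p^{j-1}$ if $p$ is odd. It is a finite connected Hopf
algebra, so its free modules are injective, and they are closed under
retracts and under tensor products with arbitrary modules.

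\begin{theorem}[Arone--Mahowald, Arone--Dwyer]
\label{layers}
Let $X$ be a sphere of odd dimension at least $3$. Then:
\begin{enumerate}
\item[(a)] $X_{(p)}\simeq\lim P_kX$, and $D_kX\simeq\ast$ unless $k$ is a
  power of $p$;
\item[(b)] $H^*(D_{p^j}X)$ is free over $\cA(j-1)$ for $j\geq 1$;
\item[(c)] $D_{p^j}X$ is, naturally in $X$, a retract of the $p$-localization
  of $\Sigma^{-j}\Sigma^\infty(X^{\wedge p^j})_{h\Gamma}$, where
  $\Gamma=(\Z/p)^j$ permutes the factors regularly. \qed
\end{enumerate}
\end{theorem}

Parts~(a) and~(b) are in~\cite{AM}. The retract in part~(c) is the Steinberg
summand~\cite[Theorems 1.8 and 1.9, Corollary 9.6]{AD}. Its identification
with $D_{p^j}X$ is natural in $X$, because it is induced by a transfer and by
the inclusion of the Tits building in the partition complex.

The first lemma extends these properties to the derivatives of a layer. The
use of Chern classes in its proof follows Mitchell~\cite{Mi} and
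Arone~\cite{Ar}. A spectrum is \emph{$c$-connective} if its homotopy vanishes
below degree $c$.

\begin{lemma}
\label{target}
Let $m\geq 3$ be odd and let $F=D_{p^j}G_m$. Then $F^{(u)}(0)$ is
contractible for $u>qp^j$. For every $u$ it is an $(mp^j-j)$-connective
$p$-local spectrum of finite type, and if $j\geq 1$ its cohomology is free
over $\cA(j-1)$.
\end{lemma}

\begin{proof}
Let $\Gamma=(\Z/p)^j$, let $W=\C^q\otimes\C[\Gamma]$, and let
$\ell=qp^j=\dim W$. By Theorem~\ref{layers}, $F$ is a retract of the
$p$-localization $\overline{F}$ of
\[V\longmapsto\Sigma^{-j}\Sigma^\infty
  (S^{\R^m\otimes\R[\Gamma]}\wedge S^{W\otimes V})_{h\Gamma}.\]
By Theorem~\ref{weiss}~(b), $\Sigma^j\overline{F}^{(u)}(V)$ is the localized
Thom spectrum of a vector bundle of rank at least $mp^j$ over
$B_u=\cJ(\C^u,W)_{h\Gamma}$. This space is empty if $u>\ell$. All the
assertions except freeness follow.

We claim that for $u<\ell$ the map $H^*(B_u)\to H^*(B_{u+1})$ is either
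injective or surjective. The projection $B_{u+1}\to B_u$ is a sphere bundle
whose Euler class is the image of the Chern class
$c_{\ell-u}=c_{\ell-u}(W)\in H^*(B\Gamma)$. The first Chern classes of the
characters of $\Gamma$ are the linear forms $y$ in a polynomial subalgebra
$\Fp[y_1,\dots,y_j]$, over which $H^*(B\Gamma)$ is free. Since $q$ is a power
of $p$,
\[\sum_ic_it^{\ell-i}=\prod_y(t+y)^q
  =t^\ell+\sum_{i=0}^{j-1}\delta_i^q\,t^{qp^i},\]
where the $\delta_i$ are the Dickson invariants, up to sign. So the nonzero
terms among $c_\ell,\dots,c_1$ form a regular sequence in $H^*(B\Gamma)$.

Suppose inductively that $H^*(B_u)$ has a finite filtration by
$H^*(B\Gamma)$-submodules whose quotients are shifts of
$H^*(B\Gamma)/(c_\ell,\dots,c_{\ell-u+1})$. This is clear for $u=0$. If
$c_{\ell-u}=0$, the Gysin sequence shows that $H^*(B_u)$ injects into
$H^*(B_{u+1})$ with cokernel a shift of $H^*(B_u)$. If $c_{\ell-u}\neq 0$, it
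acts injectively on each filtration quotient, and then
$H^*(B_{u+1})=H^*(B_u)/(c_{\ell-u})$. In both cases the induction continues,
and the claim is proved.

By the Thom isomorphism, and because the property passes to retracts, the map
$F^{(u+1)}(V)\to F^{(u)}(V)$ is injective or surjective in cohomology. So the
fibration in Theorem~\ref{weiss}~(a) gives a short exact sequence of
$\cA$-modules. If two terms of such a sequence are free over $\cA(j-1)$, it
splits over $\cA(j-1)$ and the third term is free. Every $G_m(V)$ is an odd
sphere, so $H^*(F(V))$ is free by Theorem~\ref{layers}~(b). Induction on $u$
now shows that $H^*(F^{(u)}(V))$ is free for all $u$ and $V$.
\end{proof}

The second lemma concerns the Snaith summands of $\Omega^NG_m$, for $m>N$.
These are the functors
\[Z_k(V)=(\Conf_k)_+\wedge_{\Sigma_k}(S^{m-N}\wedge S^{qV})^{\wedge k},
  \qquad k\geq 1.\]

\begin{lemma}
\label{source}
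The functor $Z_k$ is finite. After localization at $p$, the functor
$\Sigma^\infty Z_k$ is a retract of $V\mapsto\Sigma^\infty C_k\wedge S^{kqV}$,
where $C_k$ is a finite complex of dimension at most $k(m-1)$.
\end{lemma}

\begin{proof}
The space $\Conf_k$ is equivariantly homotopy equivalent to a finite free
$\Sigma_k$-complex of dimension $(N-1)(k-1)$; see~\cite{BZ}. So $Z_k$ is
built from finitely many suspensions of $V\mapsto S^{kqV}$, and is finite.

Let $\Pi$ be a Sylow $p$-subgroup of $\Sigma_k$, let $B=\Conf_k/\Pi$, and let
$\xi$ be the pullback of $\xi_k$ to $B$. The transfer makes
$\Sigma^\infty Z_k(V)$ a natural $p$-local retract of the Thom spectrum of
\[(m-N)\xi\oplus\bigl((\xi\otimes\C^q)\otimes_{\C}V\bigr)\]
over $B$. The reduced $K$-theory class of $\xi\otimes\C$ comes from the
augmentation ideal $I$ of the representation ring of $\Pi$. As $B$ is
connected and homotopy finite, some power $I^n$ maps to zero in its
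$K$-theory, and $I/I^n$ is a finite $p$-group. So the order of this class is
a power of $p$, and it therefore divides $q$. Thus $\xi\otimes\C^q$ is stably
trivial. Its rank exceeds $(N-1)(k-1)$, so it is trivial.

A unitary trivialization identifies the Thom space above with
$C_k\wedge S^{kqV}$, naturally in $V$, where $C_k$ is the Thom space of
$(m-N)\xi$. Up to homotopy $C_k$ has dimension at most
$(N-1)(k-1)+(m-N)k\leq k(m-1)$.
\end{proof}

The third lemma is a standard vanishing line. We give the argument because we
need an intercept which is independent of $j$.

\begin{lemma}
\label{vanishing}
Let $j\geq 1$, and let $\Lambda$ be a $(-b)$-connective $p$-local spectrum of
finite type whose cohomology is free over $\cA(j-1)$. If $t+b<(p^j-1)s$, then
every element of $\pi_t(\Lambda)$ of Adams filtration at least $s$ is zero.
\end{lemma}

\begin{proof}
Let $Q$ be an $\cA$-module which is free over $\cA(j-1)$ and zero below
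degree~$c$. Then $\cA\otimes_{\cA(j-1)}Q\to Q$ is a surjection from a free
$\cA$-module. Its kernel is free over $\cA(j-1)$. The kernel is also zero
below degree $c+p^j$, since $\cA$ and $\cA(j-1)$ agree below degree $p^j$.
Iterating gives a free resolution of $H^*(\Lambda)$ whose $s^{th}$ term
vanishes below degree $sp^j-b$. So the Adams $E_2$-term in stem $t$ vanishes
in filtrations $s$ and above. Freeness over $\cA(0)$ implies that the
homotopy groups of $\Lambda$ are finite, so the spectral sequence converges
to them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{factor}]
Write $G=G_m$ and $Z=\Omega^NG$. Replacing $w$ by an iterate, we may assume
that it is zero in cohomology. Put $r=3d$.

Cohen, May, and Taylor~\cite{CMT} construct James--Hopf maps on the
configuration space model of $\Omega^N\Sigma^NX$, naturally in the connected
space $X$. Their $k^{th}$ map is defined after finitely many suspensions, the
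number being the dimension of a Euclidean space in which $\Conf_k/\Sigma_k$
embeds. Taking $X=S^{m-N}\wedge S^{qV}$ gives maps
$\Sigma^{M_k}Z\to\Sigma^{M_k}Z_k$ in $\cF$. Stably these are the components
of the Snaith splitting
\[\Sigma^\infty Z\simeq\prod_{k\geq 1}\Sigma^\infty Z_k
  \simeq\bigvee_{k\geq 1}\Sigma^\infty Z_k.\]
Choose $M\geq 1$ with $M\geq M_k$ for all $k\leq r$. Adding the first $r$
maps, we obtain a cofibration sequence
\[\Sigma^MZ\stackrel{\widetilde{H}}{\longrightarrow}
  A=\bigvee_{k\leq r}\Sigma^MZ_k\longrightarrow C,
  \qquad
  \Sigma^\infty C\simeq\bigvee_{k>r}\Sigma^{M+1}\Sigma^\infty Z_k.\]
The object $A$ is finite by Lemma~\ref{source}. Let $H$ be the adjoint of
$\widetilde{H}$, and let $Y=\Nat(C,G^L)$. We will show that every element of
$\pi_t(Y)$, for $t\geq 2$, is killed by a power of $w$.

\medskip
\noindent\textbf{Step 1:} \emph{A tower for $Y$.}
The hypothesis on $L$ gives $G^L\simeq(G_{(p)})^L$. So by
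Theorem~\ref{layers}, $Y$ is the limit of the spaces
$Y_j=\Nat(C,(P_{p^j}G)^L)$. Put $Y_{-1}=\ast$. The fiber of $Y_j\to Y_{j-1}$
is $\Omega^\infty\Lambda_j$, where
\[\Lambda_j=\nat(\Sigma^\infty C,D_{p^j}G)\wedge L^\vee
  \simeq\prod_{k>r}\Sigma^{-M-1}
  \nat(\Sigma^\infty Z_k,D_{p^j}G)\wedge L^\vee.\]
By Lemma~\ref{source}, the $k^{th}$ factor is a retract of
\[\Sigma^{-M-1}C_k^\vee\wedge(D_{p^j}G)^{(kq)}(0)\wedge L^\vee.\]
By Lemma~\ref{target}, this is contractible if $k>p^j$. So only the factors
with $r<k\leq p^j$ contribute, and for these $\dim C_k\leq(m-1)p^j$. Put
$b=M+1+\dim L$. The same lemma now shows that:
\begin{enumerate}
\item[(i)] $\Lambda_j\simeq\ast$ if $p^j\leq r$;
\item[(ii)] $\Lambda_j$ is $(p^j-j-b)$-connective and of finite type;
\item[(iii)] $H^*(\Lambda_j)$ is free over $\cA(j-1)$ if $j\geq 1$.
\end{enumerate}
Let $U_j$ be the fiber of $Y\to Y_{j-1}$. Then $U_0=Y$, and there are
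fibration sequences
\[U_{j+1}\longrightarrow U_j\longrightarrow\Omega^\infty\Lambda_j\]
compatible with $w$. Since $p^j-j$ is nondecreasing in $j$, property~(ii) and
the Milnor exact sequence give
\begin{equation}
\label{conn}
\pi_t(U_j)=0\qquad\text{for }1\leq t<p^j-j-b-1.
\end{equation}

\medskip
\noindent\textbf{Step 2:} \emph{Lifting through the tower.}
Let $x\in\pi_t(U_j)$ with $t\geq 2$. If $p^j\leq r$ then $x$ lifts to
$U_{j+1}$ by~(i). Otherwise $p^j-1\geq 3d$, and we put
$s=\lfloor(t+b)/2d\rfloor+1$. The map $w$ acts on $\Lambda_j$ through
$w^\vee$, which is zero in cohomology. So the image of $w^sx$ in
$\pi_{t+sd}(\Lambda_j)$ has Adams filtration at least $s$. Moreover
\[(t+sd)+b<3ds\leq(p^j-1)s.\]
By (ii), (iii), and Lemma~\ref{vanishing}, this image is zero, and $w^sx$
lifts to $U_{j+1}$. In both cases, the product of $x$ with a power of $w$
lifts to $\pi_{t'}(U_{j+1})$, where
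\[t'+b+2d\leq\tfrac32\,(t+b+2d).\]
Now start with $x\in\pi_t(Y)$. For every $j$, the product of $x$ with some
power of $w$ lifts to $U_j$, in a degree at most $(3/2)^j(t+b+2d)$. As
$p>3/2$, this degree lies in the range~(\ref{conn}) when $j$ is large. So $x$
is killed by a power of $w$.

\medskip
\noindent\textbf{Step 3:} \emph{The factorization.}
Consider the fibration sequence
\[Y\longrightarrow\Nat(A,G^L)\xrightarrow{\widetilde{H}^*}
  \Nat(\Sigma^MZ,G^L).\]
For $ed\geq M+3$, the map $w^e\circ\alpha$ defines an element of $\pi_{ed-M}$
of the base. By Step~2, its boundary in $\pi_{ed-M-1}(Y)$ is zero once $e$ is
large enough. It then lifts to an element $g$ of
$\pi_{ed-M}\Nat(A,G^L)$, and this is the required map.
\end{proof}

\section{The exponent theorem and the construction of $\pi$}
\label{sec:exponent}

In this section we prove Theorem~\ref{main}. None of the theorems in the
Introduction is affected by replacing $v$ with an iterate. So we assume from
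now on that $d$ is even and, by the asymptotic uniqueness of $v_h$-self
maps~\cite{HS}, that
\begin{equation}
\label{central}
v\wedge 1\simeq 1\wedge v^\vee\qquad\text{on }R=K\wedge K^\vee.
\end{equation}

It is convenient to work with maps which are defined only after looping. Let
$\cD$ be either $\cF$ or the $\infty$-category of pointed spaces, and let
$\cD[\Omega^{-1}]$ be the colimit of
$\cD\xrightarrow{\Omega}\cD\xrightarrow{\Omega}\cdots$. This is the dual of
the Spanier--Whitehead construction \cite[\S C.1.1]{L}. It is a stable
$\infty$-category, and $\cD\to\cD[\Omega^{-1}]$ is the universal functor to a
stable $\infty$-category which preserves finite limits. Its mapping spectra
satisfy
\[\pi_t\hom(X,Y)=\colim_a\,[\Omega^aX,\Omega^{a+t}Y].\]
They take homotopy fibrations in either variable to fibration sequences of
spectra. In $\cD[\Omega^{-1}]$ we have $X^K=X\wedge K^\vee$, so
\[\hom(X,Y^K)\simeq\hom(X,Y)\wedge K^\vee,\qquad
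  \hom(X^K,Y)\simeq\hom(X,Y)\wedge K.\]
By~(\ref{central}), every map $X^K\to Y^K$ in $\cD[\Omega^{-1}]$ commutes
with $v$. The same is true for spectra, where we also write $\hom$ for
mapping spectra.

Let $T(h)$ be the telescope $v^{-1}K^\vee$. For any spectrum $\Lambda$ we have
$L_{T(h)}(\Lambda^K)\simeq T(h)\wedge\Lambda$. We use the following properties
of $\Phi$; see~\cite{B2} and \cite[Theorem 1.1]{K}.
\begin{enumerate}
\item[($\Phi$1)] $\Phi$ takes values in $T(h)$-local spectra and preserves
  finite limits. It therefore extends to an exact functor on spaces with
  $\Omega$ inverted.
\item[($\Phi$2)] $\Omega^\infty\Phi(Y^K)$ is naturally the telescope of
  $Y^K\to\Omega^dY^K\to\cdots$, and likewise for any other finite complex of
  type $h$ with a $v_h$-self map.
\item[($\Phi$3)] There is a natural equivalence
  $\Phi\Omega^\infty\simeq L_{T(h)}$.
\end{enumerate}
Let $\lambda\colon Y^K\to\Omega^\infty\Phi(Y^K)$ be the inclusion into the
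telescope. Each map in the telescope becomes an equivalence under $\Phi$, and
periodic homotopy groups commute with sequential colimits. Hence
$\Phi\lambda$ is an equivalence.

We now specify the data for Theorem~\ref{factor}. By the Freudenthal theorem
we can choose $N\geq 2$ so large that $\Sigma^NR$ is the suspension spectrum
of a finite suspension $L$, and that $v\wedge 1$ and the duality pairing are
represented by maps $w\colon\Sigma^dL\to L$ and $L\to S^N$. Then $L$ has
type~$h$ and $w$ is a $v_h$-self map. The pairing induces a natural map
\[\alpha\colon\Omega^NX\longrightarrow X^L.\]
In $\cD[\Omega^{-1}]$ we have $X^L=\Omega^NX\wedge R$, and $w^e\circ\alpha$
is the smash product of $\Omega^NX$ with the element
$\overline{v}^{\,e}\in\pi_{ed}(R)$ adjoint to $v^e$. The ring spectrum $R$
acts on $K^\vee$, with $\overline{v}^{\,e}$ acting as $v^e$.

\begin{lemma}
\label{nilpotence}
Let $m>N$ be odd and let $f\in\pi_t\hom(X,Y^K)$. Suppose that either
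\begin{enumerate}
\item[(a)] $X=S^m$, $Y$ is a space, and $\Phi f=0$; or
\item[(b)] $X=G_m$, $Y\in\cF$, and $\Phi(Y(V))\simeq\ast$ for every $V$.
\end{enumerate}
Then $v^ef=0$ for some $e$.
\end{lemma}

\begin{proof}
Represent $f$ by a map $\Omega^aX\to Y'=\Omega^{a+t}Y^K$. Apply
Theorem~\ref{factor}, and in case~(a) evaluate at $V=0$. This gives
$w^e\circ\alpha\simeq\Omega^Mg\circ H$ with $A$ finite. We can increase $e$
by composing $g$ with a power of $w$, so assume that $ed-M\geq a$. Consider
the composite
\begin{equation}
\label{fg}
A\stackrel{g}{\longrightarrow}\Omega^{ed-M}X^L
 \stackrel{f^L}{\longrightarrow}\Omega^{ed-M-a}(Y')^L.
\end{equation}
By ($\Phi$2) and the hypothesis, $f^L$ induces a null homotopic map between
the telescopes of $w$. So~(\ref{fg}) becomes null homotopic in the telescope
of its target. Since $A$ is finite, it is null homotopic at a finite stage.
In other words, (\ref{fg}) is itself null homotopic after a further increase
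of $e$.

It follows that $f^L\circ w^e\circ\alpha=0$ in $\cD[\Omega^{-1}]$. Up to a
shift this is the map
$f\wedge\overline{v}^{\,e}\colon X\to Y\wedge K^\vee\wedge R$. Composing with
the action of $R$ on $K^\vee$ gives $v^ef=0$.
\end{proof}

\begin{theorem}
\label{faithful}
If $X$ is spherically resolved and $Y$ is any space, then
\[\Phi\colon\hom(X,Y)\longrightarrow\hom(\Phi X,\Phi Y)\]
is a $T(h)$-equivalence. That is, $\Phi$ induces an isomorphism
\begin{equation}
\label{compare}
v^{-1}\pi_*\hom(X,Y^K)\longrightarrow\pi_*\hom(\Phi X,\Phi(Y^K)).
\end{equation}
\end{theorem}

\begin{proof}
The two statements agree because $v$ acts invertibly on $\Phi(Y^K)$.

Suppose first that $X=S^m$ with $m>N$ odd. By Lemma~\ref{nilpotence}~(a),
the map~(\ref{compare}) is injective. In particular $\hom(X,Y)$ is
$T(h)$-acyclic whenever $\Phi Y\simeq\ast$. Applying this to the fiber of
$\lambda$, we see that both vertical maps are equivalences in the commutative
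square
\[\begin{array}{ccc}
L_{T(h)}\hom(\Omega^NX,Y^K)&\longrightarrow&
  \hom(\Phi\Omega^NX,\Phi(Y^K))\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
L_{T(h)}\hom(\Omega^NX,\Omega^\infty\Phi(Y^K))&\longrightarrow&
  \hom(\Phi\Omega^NX,\Phi\Omega^\infty\Phi(Y^K))
\end{array}\]
induced by $\lambda$. On homotopy groups the top map is~(\ref{compare}),
shifted by $N$. Both sides are periodic and $Y$ may be replaced by its loop
spaces, so it is enough to prove that the top map is surjective on $\pi_0$.

Let $\varphi\colon\Phi\Omega^NX\to\Phi(Y^K)$ be given. The map $\Phi\alpha$
is the unit $\Phi\Omega^NX\to\Phi\Omega^NX\wedge R$, and $R$ acts on
$\Phi(Y^K)$. So $\varphi=\psi\circ\Phi\alpha$ for some
$\psi\colon\Phi(X^L)\to\Phi(Y^K)$. Let
$\lambda'\colon X^L\to\Omega^\infty\Phi(X^L)$ be the inclusion into the
telescope of $w$. By ($\Phi$3) there is a map of spectra
$\psi'\colon\Phi(X^L)\to\Phi(Y^K)$ with
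\[\Phi\Omega^\infty\psi'=\Phi\lambda\circ\psi\circ(\Phi\lambda')^{-1}.\]
Then $\Phi$ sends the map of spaces
$\Omega^\infty\psi'\circ\lambda'\circ\alpha$ to $\Phi\lambda\circ\varphi$.
Thus $\Phi\lambda\circ\varphi$ is in the image of the bottom map, and so
$\varphi$ is in the image of the top one. This proves the theorem for $S^m$.

Call $X$ \emph{good} if the theorem holds for $X$ and all $Y$. Both sides of
the comparison are exact in $X$. So good spaces are closed under retracts,
and if two terms of a homotopy fibration are good then so is the third. A map
of spectra is a $T(h)$-equivalence if and only if its smash product with $K$
is one, so $X$ is good if and only if $X^K$ is. In particular a sphere is
good if and only if its $p$-localization is. It remains to show that all
$p$-local spheres are good.

If $p=2$, we use James's fibrations~\cite{J}
\[S^n\longrightarrow\Omega S^{n+1}\longrightarrow\Omega S^{2n+1}.\]
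They show first that the even spheres of dimension greater than $N$ are good,
and then, by downward induction on $n$, that all spheres are. If $p$ is odd,
we use the fibrations of James and Toda~\cite{To}
\begin{gather*}
J_{p-1}(S^{2n})\longrightarrow\Omega S^{2n+1}\longrightarrow
  \Omega S^{2np+1},\\
S^{2n-1}\longrightarrow\Omega J_{p-1}(S^{2n})\longrightarrow
  \Omega S^{2np-1}.
\end{gather*}
Downward induction shows that all odd spheres are good. The even ones follow
from Serre's splitting
$\Omega S^{2n}\simeq S^{2n-1}\times\Omega S^{4n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part~(c) is the degree zero part of~(\ref{compare}). For the other parts,
note that $X^K$ is spherically resolved whenever $X$ is, by induction over
the cells of $K$.

For part~(a), the hypothesis says that $\Phi(X^K)\simeq\ast$. Apply
Theorem~\ref{faithful} to the pair $X^K$, $X$. It shows that the identity of
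$X^K$ is killed by some $v^e$ in $\cD[\Omega^{-1}]$. So $\Omega^{cd}v^e$ is
null homotopic for some $c$, and hence so is
$v^{e+c}=\Omega^{cd}v^e\circ v^c$.

For part~(b), the map $\Phi(f^K)$ is an equivalence. By the surjectivity
of~(\ref{compare}) there is a map $\pi'\colon Y^K\to\Omega^{ed}X^K$ in
$\cD[\Omega^{-1}]$ with $\Phi\pi'=v^e\circ\Phi(f^K)^{-1}$. Both composites of
$\pi'$ with $f^K$ are sent to $v^e$ by $\Phi$. By the injectivity
of~(\ref{compare}), after composing $\pi'$ with a power of $v$ and increasing
$e$ accordingly, both composites equal $v^e$ in $\cD[\Omega^{-1}]$. Choose
$c$ so that $\pi'$ is represented by a map
$\Omega^{cd}Y^K\to\Omega^{(c+e)d}X^K$ and both homotopies exist at this
stage. Then $\pi=\pi'\circ v^c$ has the required properties, with $e+c$ in
place of $e$.
\end{proof}

A similar argument applies when no map from $X$ to $Y$ is given.

\begin{proposition}
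\label{isogeny}
Let $X$ and $Y$ be spherically resolved, and suppose that the spectra
$\Phi(X^K)$ and $\Phi(Y^K)$ are equivalent. Then for some $e$ there are maps
\[\theta\colon X^K\longrightarrow\Omega^{ed}Y^K,\qquad
  \theta'\colon Y^K\longrightarrow\Omega^{ed}X^K\]
which commute with $v$ up to homotopy and satisfy
$\Omega^{ed}\theta'\circ\theta\simeq v^{2e}$ and
$\Omega^{ed}\theta\circ\theta'\simeq v^{2e}$.
\end{proposition}

\begin{proof}
Let $\varphi$ be an equivalence. By Theorem~\ref{faithful} there are maps
$\theta$ and $\theta'$ in $\cD[\Omega^{-1}]$ with $\Phi\theta=v^e\varphi$ and
$\Phi\theta'=v^e\varphi^{-1}$. By~(\ref{central}), the maps $\varphi$,
$\theta$, and $\theta'$ commute with $v$. So $\Phi$ sends both composites to
$v^{2e}$. By injectivity, the composites equal $v^{2e}$ after $e$ is
increased. All these maps and homotopies exist after looping $cd$ times, for
some $c$. Precomposing $\theta$ and $\theta'$ with $v^c$ removes the loops.
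\end{proof}

\section{The higher suspensions and the $v_1$-torsion of spheres}
\label{sec:applications}

In this section we prove Theorems~\ref{uniform} and~\ref{heightone}. We first
recall the functors in~(\ref{eqA}). For a space $X$, define $\Psi_X\in\cF$ by
$\Psi_X(U)=\Omega^U\Sigma^UX$, and put
\[F_k(X)=\Nat(\cJ_{k-1}(0,-),\Psi_X).\]
The fibrations~(\ref{eqA}) come from Theorem~\ref{weiss}~(a).

Arone~\cite{Ar} showed that $\Phi F_{k+1}(X)\simeq\ast$ when $X$ is an odd
sphere and $k\geq p^h$. Indeed, by~\cite{AM} an odd sphere maps by a
$v_h$-periodic equivalence to its Goodwillie approximation of degree $p^h$.
Since $\cJ_k(0,-)$ is finite, we may therefore replace $\Psi_X(U)$ by
$\Omega^UP_{p^h}(\Sigma^UX)$. The layers of this functor are homogeneous in
$U$ of degrees $p^j-1<k$, so their $k^{th}$ derivatives vanish by
Theorem~\ref{weiss}~(b).

\begin{proof}[Proof of Theorem~\ref{uniform}]
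Let $N$ be as in Section~\ref{sec:exponent} and $q$ as in
Section~\ref{sec:factor}. For odd $m>N$, define $X_m\in\cF$ by
$X_m(V)=F_{k+1}(G_m(V))$. Then $\Phi(X_m(V))\simeq\ast$ for every $V$. By
Lemma~\ref{nilpotence}~(b), the spectrum $\hom(G_{m'},X_m)$ is $T(h)$-acyclic
for every odd $m'>N$.

The fibrations~(\ref{eqA}) are natural, so $X_m$ is obtained from
$G_m,G_{m+2},\dots,G_{m+2k}$ by finite limits in $\cF$. The same is then
true of $X_m^K$. Hence $\hom(X_m^K,X_m)$ is $T(h)$-acyclic. As in the proof
of Theorem~\ref{main}~(a), it follows that some $v^{e(m)}$ is null homotopic
on $X_m^K$, as a map in $\cF$. Evaluating at $V=\C^i$ shows that this one
power is null homotopic on $F_{k+1}(S^{m+2qi})^K$ for every $i\geq 0$.

The finitely many odd $m$ with $N<m\leq N+2q$ account in this way for all odd
spheres of dimension greater than $N$. Theorem~\ref{main}~(a) applies to each
of the finitely many others. Let $e$ be the largest of the resulting
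exponents. The exact sequence of~(\ref{eqA}) shows that $v^e$ kills the
kernel and cokernel of $\sigma_k$, and the statement about iterates follows
by induction on $t$.
\end{proof}

From now on $h=1$, so that $L_{T(1)}=L_{K(1)}$ by the theorems of Mahowald
and Miller.

\begin{proof}[Proof of Theorem~\ref{heightone}~{\normalfont (a)}]
For odd $p$, Thompson's calculation~\cite{Th} (see also~\cite{B1}) gives
\[\Phi S^{2n+1}\simeq L_{K(1)}\Sigma^\infty(S^{2n}\cup_{p^n}e^{2n+1}).\]
The identity map of $K^\vee$ has order $p$. Therefore
\[\Phi\bigl((\Omega^{2n-2}S^{2n+1})^K\bigr)\simeq
  L_{K(1)}(\Sigma^2K^\vee\vee\Sigma^3K^\vee),\]
which is independent of $n\geq 1$. Apply Proposition~\ref{isogeny} with
$X=S^3$ and $Y=\Omega^{2n-2}S^{2n+1}$. The formulas for the two composites
give the assertions about the kernel and image of $\theta$.

Suppose that $v^c$ kills the $v$-power torsion in $\pi_*(X;K)$, and let
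$y\in\pi_*(Y;K)$ be $v$-power torsion. Then so is $\theta'y$, and hence
$v^{c+2e}y=\theta(v^c\theta'y)=0$. The converse is symmetric. Looping does
not affect whether the torsion has bounded order, since a fixed power of $v$
moves every class above the omitted degrees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{heightone}~{\normalfont (b)}]
Consider the maps
\[S^n\xrightarrow{E^\infty}QS^n_{(p)}\stackrel{\rho}{\longrightarrow}
  \Omega^\infty L_{K(1)}\Sigma^\infty S^n,\]
where $\rho$ is induced by localization. The solution of the Adams conjecture
splits the image of $J$ space off $Q_0S^0_{(p)}$; see
\cite[Chapters V and VIII]{May}. This gives a map $J\to Q_0S^0_{(p)}$ whose
composite with $\Omega^n\rho$ is an isomorphism on homotopy groups in all
large degrees. So $\rho$ has a right inverse $s$ in $\cD[\Omega^{-1}]$.

By ($\Phi$3), $\Phi\rho$ is an equivalence, so $\Phi s$ is its inverse and
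$\Phi(E^\infty-s\rho E^\infty)=0$. Apply Theorem~\ref{faithful} to the pair
$(S^n)^K$, $QS^n_{(p)}$. It gives integers $e$ and $c$ such that
\[v^eE^\infty x=v^es\rho E^\infty x
  \qquad\text{for all }x\in\pi_i(S^n;K)\text{ with }i\geq cd.\]
Now let $x\in\pi_*(S^n;K)$ be any class for which $E^\infty x$ is $v$-power
torsion. The map $v$ acts bijectively on the homotopy of
$(L_{K(1)}\Sigma^\infty S^n)^K$, so $\rho E^\infty x=0$. The displayed
formula, applied to $v^cx$, gives $v^{e+c}E^\infty x=0$.
\end{proof}

\end{document}
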